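\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\lt}{\mathsf{local}}
\newcommand{\offset}{\mathsf{offset}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Routing in Planar Graphs Needs Almost Linear Tables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A routing scheme gives every node of a network a short label and a local table. From its own table and the label of a destination, a node must find an edge that starts a shortest path to that destination. In a tree on $n$ nodes, $(1+o(1))\log n$ bits suffice for both the labels and the tables, and even the second-order term is now known. For unweighted planar graphs with short labels, not even the exponent of $n$ in the size of a table was known. Gavoille and Hanusse [ICALP 1999] showed that $\Oh(n)$ bits suffice, while the lower bounds have stayed at about $\sqrt n$.

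We close this gap up to polylogarithmic factors. With labels of length $L$, unweighted planar graphs of maximum degree 4 need tables of $\Omega(n/(L^{2}\log n))$ bits, even on average and even if the scheme chooses the port numbers. For $L=\Oh(\log n)$ this is $\Omega(n/\log^{3}n)$, and we complement it with an upper bound of $\Oh(n(\log\log n)^{2}/\log n)$. More generally, with additive stretch $1\le\beta\le n^{1/3}$ and polylogarithmic labels, the optimal size of a table is $\tilde\Theta(n/\beta^{2})$. The same construction shows that interval routing in planar graphs needs $\Omega(n/\log^{3}n)$ intervals on some edge, and that constant treewidth already forces tables of $n^{1-\varepsilon}$ bits when the labels are logarithmic.
\end{abstract}

\section{Introduction}

The simplest way to route packets along shortest paths is to let every node keep a table with one entry for each destination. Compact routing asks how much of this table can be discarded when the designer of the network may choose the addresses of the nodes, called labels. A label travels with every packet, so it should be short: $\Oh(\log n)$ bits, or at most polylogarithmic. In the designer-port model the designer also numbers the edges outgoing from every node. For general graphs this freedom is of little use. Gavoille and P\'erenn\`es~\cite{GP96} proved that with labels from $\{1,\ldots,n\}$ the trivial $\Oh(n\log n)$ bits per node are optimal. One must therefore either accept longer routes, as in the schemes of Thorup and Zwick~\cite{TZ01}, or restrict the network.

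\paragraph{Routing in trees.}
In trees almost the whole table can be discarded. Fraigniaud and Gavoille~\cite{FG01} and Thorup and Zwick~\cite{TZ01} showed that $\Oh(\log n)$ and $(1+o(1))\log n$ bits, respectively, are enough, with the label of a node also serving as its table. Gawrychowski, Janczewski, and {\L}opusza\'nski~\cite{GJL} reduced this to $\log n+\Oh((\log\log n)^{2})$, and Li~\cite{Li26} recently proved their second-order term optimal. The paper~\cite{GJL} also considers labels and local tables separately, and obtains labels of length $\log n+\Oh(1)$ with tables of size $\Oh(\log n\log\log n)$. We work in this model and ask how far beyond trees such savings extend.

\paragraph{Routing in planar graphs.}
Planar graphs are the natural next class, and routing in them has been studied since the work of Frederickson and Janardan~\cite{FJ88}. If the routes may be longer by a factor of $1+\varepsilon$, polylogarithmic labels and tables suffice, as shown by Thorup~\cite{Thorup04}. For shortest paths, Gavoille and Hanusse~\cite{GH99} constructed tables of $8n+o(n)$ bits, and Lu~\cite{Lu10} improved the constant to $7.181$.

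To our knowledge, all previous lower bounds stop at about $\sqrt n$. Abraham, Gavoille, and Malkhi~\cite{AGM05} proved a polynomial lower bound, whose exponent is $1/2$ for weighted planar graphs. For unweighted planar graphs and polylogarithmic labels, $\tilde\Omega(\sqrt n)$ follows from the work of Gavoille and Sommer~\cite{GS11}. (The tilde hides polylogarithmic factors.) The gap is the same for the much weaker interval routing schemes, in which the destinations assigned to an edge are listed as intervals of labels. There, $\Omega(\sqrt n)$ intervals are known to be necessary~\cite{GP96b,Gav00}, and $\Oh(n)$ trivially suffice.

\paragraph{Additive stretch.}
A scheme has additive stretch $\beta$ if every route has at most $\beta$ more edges than a shortest path. For polylogarithmic labels, Gavoille and Sommer~\cite{GS11} proved that this requires tables of $\tilde\Omega(n/\beta^{2})$ bits in general graphs, but obtained only $\tilde\Omega(\sqrt n/\beta)$ in planar graphs. They also designed a scheme for planar graphs in which the additive stretch and the size of the tables are both $\tilde\Oh(n^{1/3})$. Their planar lower bound leaves open whether both could be $\tilde\Oh(n^{1/4})$.

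\begin{table}[t]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|c|c|}
\hline
\textbf{Problem} & \textbf{Lower bound} & \textbf{Upper bound}\\
\hline
Shortest paths, bits per node & $\tilde\Omega(\sqrt n)$ \cite{GS11} & $7.181n+o(n)$ \cite{Lu10}\\
 & $\boldsymbol{\Omega(n/\log^{3}n)}$ & $\boldsymbol{\Oh(n(\log\log n)^{2}/\log n)}$\\
\hline
Additive stretch $\beta\ge1$, bits per node & $\tilde\Omega(\sqrt n/\beta)$ \cite{GS11} & $\tilde\Oh(n^{1/3})$ at $\beta=\tilde\Theta(n^{1/3})$ \cite{GS11}\\
 & $\boldsymbol{\tilde\Omega(n/\beta^{2})}$ & $\boldsymbol{\tilde\Oh(n/\beta^{2})}$ for $\beta\le n^{1/3}$\\
\hline
Shortest paths, intervals per edge & $\Omega(\sqrt n)$ \cite{GP96b} & $\Oh(n)$ (trivial)\\
 & $\boldsymbol{\Omega(n/\log^{3}n)}$ & \\
\hline
\end{tabular}
\caption{Routing in unweighted planar graphs with labels of length $\Oh(\log n)$. The bounds in bold are proved in this paper.}
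\label{tab:results}
\end{table}

\paragraph{Our results.}
We prove that a scheme for unweighted planar graphs with labels of length $L$ and additive stretch $\beta\ge0$ needs tables of
\[
\Omega\left(\frac{n}{(\beta+1)^{2}L^{2}\log n}\right)
\]
bits (Theorem~\ref{th:main}). The bound holds for the average table, for graphs of maximum degree 4, in the designer-port model, and with headers of any length that may be rewritten on the way. In particular, shortest-path routing with polylogarithmic labels needs $\tilde\Omega(n^{2})$ bits in total, although the graph itself can be described with $\Oh(n)$ bits. Up to polylogarithmic factors, planar graphs are thus as hard as general graphs, and the trivial table is optimal.

Two upper bounds show how close to tight this is. With labels of length $\Oh(\log n)$, tables of $\Oh(n(\log\log n)^{2}/\log n)$ bits suffice for shortest paths (Theorem~\ref{th:sublinear}). The optimal size is therefore $n/\log^{\Theta(1)}n$; we do not determine the exponent of the logarithm. For $1\le\beta\le n^{1/3}$, tables of $\tilde\Oh(n/\beta^{2})$ bits suffice (Theorem~\ref{th:additive}), so the trade-off is tight throughout this range, and the scheme of Gavoille and Sommer is optimal up to polylogarithmic factors. Table~\ref{tab:results} lists these bounds. In Section~\ref{sec:extensions} we derive consequences for bounded treewidth, minor-closed classes, and interval routing.

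\paragraph{Overview of the methods.}
The outline of the lower bound is known. We hide an arbitrary $a\times b$ binary matrix in the routing decisions of $a$ sources about $b$ targets. As in the lower bounds for general graphs~\cite{GP96,GS11}, we take $a$ only slightly larger than $L$. The labels of the targets then cannot hold the matrix, so a typical source must store $\Omega(b)$ bits. To do this in a planar graph, one first stores the matrix in distances, an idea of Gavoille, Peleg, P\'erenn\`es, and Raz~\cite{GPPR}, and then turns distances into routing decisions, as in~\cite{AGM05,GS11}. The question is how many nodes this takes.

Suppose that the sources and the targets lie on two disjoint arcs of one face. The difference between the distances from two sources is then monotone along the targets. If it is to carry fresh information at every target, the sources must be $\Omega(b)$ apart. In a grid with a row for every source and a column for every target, each of the $b$ columns has to keep the rows this far apart. With edges of unit length this costs $\Omega(b^{2})$ nodes, which explains the barrier at $\sqrt n$.

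Our contribution is a planar graph that stores the matrix using only $\Oh(a^{2}b\log b)$ nodes (Section~\ref{sec:matrix}). We send a bundle of $a$ parallel paths down a binary tree with the targets at the leaves, and keep the paths only as far apart as the number of targets that they still serve. To split a bundle in two, its paths must cross, and they do so in a triangular grid. In the $\ell_{1}$ metric, the hypotenuse of a right isosceles triangle is exactly twice as long as a leg. As a result, the spacing exactly doubles from one level to the next while the number of bundles halves, and all levels have the same cost. Any constant larger than 2 would lose a polynomial factor.

Section~\ref{sec:lower} joins this graph to its mirror image and derives the lower bound. The upper bounds in Section~\ref{sec:upper} use standard separator techniques.

\section{Preliminaries}
\label{sec:preliminaries}

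Networks are connected, undirected, unweighted graphs on $n$ nodes. We write $d_{G}(u,w)$ for the distance in $G$, and omit the subscript when the graph is clear. Logarithms are binary. While building the hard networks we use edges with positive integer lengths, which are replaced by paths at the end. The \emph{total length} of such a graph is the sum of the lengths of its edges.

A routing scheme for a family of graphs has two parts.

\begin{definition}
Given a graph from the family, the \emph{encoder} chooses two binary strings for every node $u$: a label $\ell(u)$ and a local table $\lt(u)$. It also numbers the edges at $u$ with the ports $1,\ldots,\deg(u)$.
\end{definition}

\begin{definition}
A packet for a node $w$ starts with the header $\ell(w)$. When it is at a node $u$, the \emph{decoder} is given $\lt(u)$, the header, and the port through which the packet arrived, if any. It either accepts the packet or returns a port and a new header. The scheme has \emph{additive stretch} $\beta$ if, for all $u$ and $w$, a packet for $w$ starting at $u$ is accepted at $w$ after traversing at most $d(u,w)+\beta$ edges.
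\end{definition}

Shortest-path routing is the case $\beta=0$. The tables have \emph{average size} at most $S$ if $\sum_{u}|\lt(u)|\le nS$ for every graph on $n$ nodes in the family.

\paragraph{Computational model.}
The decoder is an arbitrary function that may depend on $n$ but not on the graph. Everything that a node knows, including its own label if it needs it, is counted in its table. We do not restrict the running time or the length of a header. The schemes with local tables of~\cite{GJL} are the special case in which $\beta=0$ and the header never changes.

\section{Storing a matrix in planar distances}
\label{sec:matrix}

Fix a power of two $a\ge2$ and an integer $R\ge2$. For the main theorem $R=2$ is enough. Let
\[
\lambda_{h}=2R\cdot2^{h}\qquad\text{for } h=0,1,\ldots
\]
For every $a\times2^{h}$ matrix $M$ with entries in $\{0,\ldots,R-1\}$, we define a graph $F_{h}(M)$ with \emph{inputs} $x_{1},\ldots,x_{a}$ and \emph{outputs} $z_{1},\ldots,z_{2^{h}}$.

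\subsection{Construction}

\paragraph{One column.}
To obtain $F_{0}(M)$, take a complete binary tree with $a$ leaves and edges of length 1. Its root is the output $z_{1}$. Join the $i$-th leaf from the left to a new node $x_{i}$ by an edge of length $aR+2M_{i,1}$.

\paragraph{Doubling the number of columns.}
Let $h\ge1$, and let $M'$ and $M''$ be the left and right halves of $M$. The \emph{triangle} has the node set
\[
\{(i,j):1\le i\le j\le a\}.
\]
Two of its nodes are joined by an edge of length $\lambda_{h-1}$ if they agree in one coordinate and differ by 1 in the other. The nodes $(1,j)$ form its \emph{left leg}, and the nodes $(j,a)$ form its \emph{right leg}.

The graph $F_{h}(M)$ consists of the triangle and disjoint copies of $F_{h-1}(M')$ and $F_{h-1}(M'')$, called the left and right child. For every $j$, we add an edge of length 1 from $(1,j)$ to the $j$-th input of the left child, and another from $(j,a)$ to the $j$-th input of the right child. The inputs of $F_{h}(M)$ are $x_{i}=(i,i)$. Its outputs are those of the left child followed by those of the right child. See Figure~\ref{fig:triangle}.

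\begin{figure}[t]
\centering
\begin{tikzpicture}[scale=0.7]
\foreach \p in {1,...,4}{
  \foreach \q in {\p,...,4}{
    \coordinate (v\p\q) at (\p+\q,\p-\q);
    \fill (v\p\q) circle (3pt);
  }
}
\draw[very thick] (v11)--(v14) (v22)--(v24) (v33)--(v34);
\draw[very thick] (v22)--(v12) (v33)--(v13) (v44)--(v14);
\foreach \q in {1,...,4}{
  \draw (v1\q)--(\q,-4.5);
  \draw (v\q4)--(\q+5,-4.5);
  \fill (\q,-4.5) circle (3pt);
  \fill (\q+5,-4.5) circle (3pt);
  \node[above] at (v\q\q) {$x_{\q}$};
}
\draw (0.5,-4.5) rectangle (4.5,-6);
\draw (5.5,-4.5) rectangle (9.5,-6);
\node at (2.5,-5.3) {$F_{h-1}(M')$};
\node at (7.5,-5.3) {$F_{h-1}(M'')$};
\end{tikzpicture}
\caption{The graph $F_{h}(M)$ for $a=4$. Thick edges have length $\lambda_{h-1}$ and thin edges have length 1. To reach an output from $x_{i}$, it is optimal to go straight to the $i$-th input of the appropriate child.}
\label{fig:triangle}
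\end{figure}

The matrix affects only the lengths of the edges, and every edge is at least as long in $F_{h}(M)$ as in $F_{h}(0)$.

\subsection{Distances}

The paths from different inputs cross in every triangle. The next lemma shows that nothing is gained by switching from one to another.

\begin{lemma}
\label{lem:distances}
For all inputs $x_{i},x_{j}$ and every output $z_{p}$, the distances in $F_{h}(M)$ satisfy:
\begin{enumerate}
\item[(i)] $d(x_{i},x_{j})\ge\lambda_{h}|i-j|$,
\item[(ii)] $|d(x_{i},z_{p})-d(x_{j},z_{p})|\le\lambda_{h}|i-j|$,
\item[(iii)] $d(x_{i},z_{p})=d_{F_{h}(0)}(x_{i},z_{p})+2M_{i,p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $h$. In $F_{0}(M)$, distinct inputs are at distance at least $2aR=a\lambda_{0}$, which gives (i). Moreover, $d(x_{i},z_{1})=aR+\log a+2M_{i,1}$. This gives (iii), and also (ii) because $0\le 2M_{i,1}<\lambda_{0}$.

Let $h\ge1$ and $\lambda=\lambda_{h-1}$. Suppose that a path leaves the triangle, enters a child at its $j$-th input, and next returns to the triangle from the $j'$-th input of that child. By (i) for the child, this excursion has length at least $\lambda|j-j'|$. Its endpoints are joined by a segment of a leg of length exactly $\lambda|j-j'|$. Hence all excursions can be removed without making the path longer.

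It follows that the distance between two nodes of the triangle is attained inside the triangle. There it equals $\lambda$ times their $\ell_{1}$ distance: a monotone lattice path stays in the triangle if it first makes the steps that increase $j-i$ and then those that decrease it. In particular,
\[
d(x_{i},x_{j})=2\lambda|i-j|=\lambda_{h}|i-j|.
\]
This proves (i), and (ii) follows by the triangle inequality.

For (iii), let $f(j)$ be the distance from the $j$-th input to $z_{p}$ inside the child that contains $z_{p}$. A path from $x_{i}$ to $z_{p}$ without excursions runs in the triangle to some node of a leg, enters this child, and stays there. For the left child we obtain
\[
d(x_{i},z_{p})=\min_{j}\bigl(\lambda(i-1)+\lambda|i-j|+1+f(j)\bigr)=\lambda(i-1)+1+f(i),
\]
because $f(i)\le f(j)+\lambda|i-j|$ by (ii) for the child. For the right child, in the same way,
\[
d(x_{i},z_{p})=\min_{j}\bigl(\lambda|i-j|+\lambda(a-i)+1+f(j)\bigr)=\lambda(a-i)+1+f(i).
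\]
In both cases the term added to $f(i)$ does not depend on $M$, so (iii) follows from (iii) for the child.
\end{proof}

\subsection{Size and structure}

\begin{lemma}
\label{lem:structure}
The graph $F_{h}(M)$ has total length $\Oh(a^{2}R\,2^{h}(h+1))$ and treewidth at most $4a$. Its inputs and outputs have degree at most 2, and all other nodes have degree at most 4. It has a planar drawing in a rectangle, with the inputs in order on the top side and the outputs in order on the bottom side.
\end{lemma}

\begin{proof}
There are $2^{h}$ copies of $F_{0}$, each of total length $\Oh(a^{2}R)$. For every $g\in\{1,\ldots,h\}$ there are $2^{h-g}$ triangles with edges of length $\lambda_{g-1}=R2^{g}$. Together with the edges to their children, they have total length $\Oh(a^{2}R2^{h})$. Summing over $g$ gives the first claim.

A node of the triangle has at most one edge in each of the four lattice directions, since the edges to the children replace the missing edges to $(0,j)$ and $(j,a+1)$. An input $(i,i)$ uses only two directions. The bounds on the degrees follow by induction.

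The required drawing clearly exists for the tree $F_{0}$. For $h\ge1$, draw $(i,j)$ at the point $(i+j,i-j)$ and put the children side by side below the triangle, as in Figure~\ref{fig:triangle}. From left to right, the lower boundary of the triangle visits $(1,1),\ldots,(1,a),(2,a),\ldots,(a,a)$. The edges to the children can therefore be drawn without crossings.

Finally, we build a tree decomposition of width at most $4a$ that has all inputs in one bag. For $F_{0}$, add the inputs to every bag of a decomposition of width 1. For $h\ge1$, the triangle is a subgraph of the $a\times a$ grid, so it has a decomposition of width at most $a$. Add the $3a$ inputs of $F_{h}(M)$ and of its children to every bag. Then attach the decompositions of the children by the bags that contain their inputs.
\end{proof}

\section{Lower bound}
\label{sec:lower}

This section is devoted to our main result.

\begin{theorem}
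\label{th:main}
Let $L\ge1$ and $\beta\ge0$ be integers. Consider a routing scheme with additive stretch $\beta$ for unweighted planar graphs on $n$ nodes with maximum degree at most 4. If the labels have length at most $L$ and the tables have average size at most $S$, then
\[
S+1=\Omega\left(\frac{n}{(\beta+1)^{2}L^{2}\log n}\right).
\]
\end{theorem}

We prove a more general statement, which also tracks the treewidth. Theorem~\ref{th:main} is the case in which $R=2$ and $a$ is the smallest power of two that is at least $2(L+1)$.

\begin{proposition}
\label{prop:general}
Let $a\ge2$ be a power of two and let $R\ge2$ be an integer with $a\log R\ge2(L+1)$. Even if the scheme in Theorem~\ref{th:main} works only for graphs of treewidth at most $8a+1$, we have
\[
S+1=\Omega\left(\frac{n}{(\beta+1)^{2}a^{2}R^{2}\log n}\right),
\]
where the hidden constant is absolute.
\end{proposition}

\subsection{Hard graphs}

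Let $b=2^{h}$ and $m$ be powers of two, to be fixed later, and let $M$ be an $a\times b$ matrix with entries in $\{0,\ldots,R-1\}$.

\paragraph{One half.}
The graph $H(M)$ is obtained from $F_{h}(M)$ by making every input $x_{i}$ the root of a new complete binary tree with edges of length 1 and leaves $s_{i,1},\ldots,s_{i,m}$. These trees serve only to make the bound hold on average. The nodes $s_{i,k}$ and the outputs $z_{p}$ are the \emph{terminals}. The distance from $s_{i,k}$ to $z_{p}$ in $H(0)$ does not depend on $k$, and we denote it by $D_{i,p}$. By Lemma~\ref{lem:distances}, the same distance in $H(M)$ is $D_{i,p}+2M_{i,p}$.

\paragraph{Joining the halves.}
Take disjoint copies $H^{+}$ of $H(M)$ and $H^{-}$ of $H(0)$, and write $v^{+}$ and $v^{-}$ for the two copies of a node $v$. The graph $G(M)$ is obtained by joining the copies of every terminal with a path of unit edges, called a \emph{bridge}:
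\begin{itemize}
\item The bridge between $s_{i,k}^{+}$ and $s_{i,k}^{-}$ has length $2R+1$. We call it a \emph{bridge of row $i$}.
\item The bridge between $z_{p}^{+}$ and $z_{p}^{-}$ has length $2R$. Its middle node is the \emph{target} $t_{p}$.
\end{itemize}

By Lemma~\ref{lem:structure}, $H(M)$ can be drawn in a disc with the terminals on the boundary. Put $H^{+}$ on a northern cap of a sphere, put $H^{-}$ on the southern cap as its mirror image, and draw the bridges along meridians. This shows that $G(M)$ is planar. Its maximum degree is at most 4. Its treewidth is at most $8a+1$. Indeed, take a decomposition of $H(M)$ of width at most $4a$ and replace every node by its two copies. This covers the bridges viewed as single edges, and subdividing edges does not increase the treewidth.

\begin{lemma}
\label{lem:mirror}
In $G(M)$ we have $d(s_{i,k}^{+},t_{p})=D_{i,p}+2M_{i,p}+R$ and $d(s_{i,k}^{-},t_{p})=D_{i,p}+R$.
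\end{lemma}

\begin{proof}
Consider a path from a copy of $s_{i,k}$ to a copy of $z_{p}$ that traverses at least one bridge. Deleting the bridges from the path and forgetting the signs gives a walk from $s_{i,k}$ to $z_{p}$ in $H(0)$, and no edge becomes longer. The path therefore has length at least $D_{i,p}+2R>D_{i,p}+2M_{i,p}$.

Without bridges, the shortest path has length $D_{i,p}+2M_{i,p}$ in $H^{+}$ and $D_{i,p}$ in $H^{-}$. These are thus the distances from $s_{i,k}^{+}$ and $s_{i,k}^{-}$, respectively, to the set $\{z_{p}^{+},z_{p}^{-}\}$. Every path to $t_{p}$ passes through this set, and $t_{p}$ is at distance $R$ from both of its nodes.
\end{proof}

\paragraph{Removing the lengths.}
Replace every edge of $G(M)$ of length $\lambda$ by a path of $(\beta+1)\lambda$ edges. By Lemma~\ref{lem:structure}, the resulting unweighted graph has at most
\[
C(\beta+1)\bigl(a^{2}Rb(h+1)+aRm\bigr)
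\]
nodes, for an absolute constant $C\ge1$. We now let $b$ and $m$ be the largest powers of two such that
\begin{equation}
\label{eq:choice}
b\le\frac{n}{2C(\beta+1)a^{2}R\log n}
\qquad\text{and}\qquad
m\le\frac{n}{2C(\beta+1)aR}.
\end{equation}
If the first fraction is less than 1, then Proposition~\ref{prop:general} holds simply because $S+1\ge1$. So we may assume that both $b\ge1$ and $m\ge1$ exist. Then $h+1\le\log n$, and the graph has at most $n$ nodes. We attach a pendant path to $t_{1}$ to reach exactly $n$ nodes, and call the result $G^{*}(M)$. It is still planar, with maximum degree at most 4 and treewidth at most $8a+1$.

\subsection{Recovering the matrix}

In $G^{*}(M)$, every bridge of a row has $q=(\beta+1)(2R+1)-1$ inner nodes, all of degree 2. Run the encoder on $G^{*}(M)$. The \emph{record} of such a bridge lists its inner nodes in order, starting from $H^{+}$. For each of them it gives the local table and one bit telling which port leads towards $H^{+}$.

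\begin{lemma}
\label{lem:recover}
There is a procedure, independent of $M$, that computes $M_{i,p}$ from $\ell(t_{p})$ and the record of any bridge of row $i$.
\end{lemma}

\begin{proof}
Let $s^{+}$ and $s^{-}$ be the ends of the bridge. For $\alpha\in\{1,\ldots,R\}$, let $u_{\alpha}$ be its inner node that lies $(\beta+1)\alpha$ edges from $s^{+}$. A packet from $u_{\alpha}$ to $t_{p}$ must reach an end of the bridge. By Lemma~\ref{lem:mirror}, the shortest walks to $t_{p}$ that reach $s^{+}$ first and $s^{-}$ first have lengths
\[
(\beta+1)(\alpha+D_{i,p}+2M_{i,p}+R)
\qquad\text{and}\qquad
(\beta+1)(2R+1-\alpha+D_{i,p}+R),
\]
respectively. The smaller of these numbers is $d(u_{\alpha},t_{p})$. They differ by an odd multiple of $\beta+1$, so the larger one exceeds $d(u_{\alpha},t_{p})+\beta$. Consequently,
\begin{equation}
\label{eq:decision}
\text{the packet reaches $s^{+}$ first}\quad\Longleftrightarrow\quad\alpha+M_{i,p}\le R.
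\end{equation}
Until the packet reaches an end, it visits only inner nodes of the bridge. Given the record and the initial header $\ell(t_{p})$, we can therefore simulate the decoder and learn which end comes first. By~\eqref{eq:decision}, this end is $s^{+}$ for exactly $R-M_{i,p}$ values of $\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:general}]
In every row, choose the bridge whose inner nodes have the smallest total size of tables. There are $m$ bridges in each row and all bridges are disjoint, so the tables on the $a$ chosen bridges have total size at most $nS/m$.

Describe $M$ by the labels of the $b$ targets and the records of the chosen bridges. Write each label using exactly $L+1$ bits, and precede a table of $y$ bits with $y$ ones and a zero. The description is self-delimiting and has at most
\[
b(L+1)+2nS/m+2aq
\]
bits. By Lemma~\ref{lem:recover}, the $R^{ab}$ matrices have distinct descriptions, so this quantity is at least $ab\log R$.

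By assumption, $b(L+1)\le\frac12ab\log R$. By the choice of $m$, we have $n/m<4C(\beta+1)aR\le4Caq$. Hence
\[
\tfrac12ab\le\tfrac12ab\log R\le2nS/m+2aq\le8Caq(S+1),
\]
that is, $S+1\ge b/(16Cq)$. Now $q\le3(\beta+1)R$, and $b$ is more than half of the first fraction in~\eqref{eq:choice}. The claimed bound follows.
\end{proof}

\section{Upper bounds}
\label{sec:upper}

\subsection{Sublinear tables for shortest paths}

We first show that Theorem~\ref{th:main} cannot be improved to $\Omega(n)$ for logarithmic labels.

\begin{theorem}
\label{th:sublinear}
Unweighted planar graphs on $n$ nodes have a shortest-path routing scheme with labels of length $\Oh(\log n)$ and tables of $\Oh(n(\log\log n)^{2}/\log n)$ bits. The header is never changed.
\end{theorem}

Given a partition of the edges of a graph, a \emph{piece} is the subgraph formed by one part. A node of a piece is a \emph{boundary node} if it has an edge outside the piece. We use the following form of the divisions of Frederickson~\cite{Fre87}. It is obtained by triangulating the graph, taking the recursive division of Klein, Mozes, and Sommer~\cite{KMS13}, and deleting the added edges.

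\begin{lemma}[\cite{Fre87,KMS13}]
\label{lem:division}
Let $2\le t\le T\le\sqrt n$. The edges of a planar graph on $n$ nodes have a partition into $\Oh(n/T^{2})$ big pieces, each with $\Oh(T^{2})$ nodes and $\Oh(T)$ boundary nodes, and a refinement of it into $\Oh(n/t^{2})$ small pieces, each with $\Oh(t^{2})$ nodes and $\Oh(t)$ boundary nodes.
\end{lemma}

We may assume that $n$ is large. Apply the lemma with $t=\lceil\log n/\log\log n\rceil$ and $T=\lceil\log n\rceil^{2}$. Let $\hat P$ be the big piece containing a small piece $P$. Number the small pieces so that those inside one big piece are consecutive, and fix an order of the nodes in every piece. A \emph{port towards} $x$ is a port that starts a shortest path to $x$.

\paragraph{Ports and labels.}
A node $x$ gives consecutive ports to its edges in each big piece $Q$. The port of such an edge is thus $\offset(x,Q)$ plus a number of $\Oh(\log\log n)$ bits, which we call its \emph{rank}.

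For a node $w$, choose a small piece $P$ that contains it. The label $\ell(w)$ stores the number of $P$ and the position of $w$ in $P$. For every boundary node $x$ of $P$, it also stores $d_{P}(x,w)$, which may be infinite. If this distance is finite and positive, it stores the rank at $x$ of the first edge of a shortest path from $x$ to $w$ in $P$. In total this takes $\log n+\Oh(t\log\log n)=\Oh(\log n)$ bits.

\paragraph{Tables.}
The table $\lt(u)$ contains $\ell(u)$, the number of boundary nodes of every piece, and three further parts.
\begin{enumerate}
\item For every big piece $Q$: the number of its small pieces, a port towards each boundary node $y\ne u$ of $Q$, and $\offset(u,Q)$ if $u\in Q$. This takes $\Oh((n/T)\log n)=\Oh(n/\log n)$ bits.
\item For every small piece $P$ and every boundary node $x$ of $P$: whether $x=u$, the value $d(u,x)\bmod K$, and a port towards $x$ if $x\ne u$. Here $K=\Oh(t^{2})$ is a fixed number larger than twice the number of nodes in any small piece.
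\item If $u$ is a non-boundary node of a small piece $P$: the number of $P$ and a port towards every other node of $P$. There is at most one such piece, so this takes polylogarithmic space.
\end{enumerate}
A port in part 2 needs only $\Oh(\log\log n)$ bits. To see this, take a shortest path from $u$ to $x$. If its first edge is in $\hat P$, store the rank of that edge. Otherwise, the first node $y\ne u$ of the path that belongs to $\hat P$ is a boundary node of $\hat P$. Every port towards $y$ is also a port towards $x$, so it is enough to point to $y$ in the list for $\hat P$ from part 1. Hence part 2 takes $\Oh((n/t)\log\log n)$ bits, which dominates the size of the table.

\paragraph{Decoder.}
If the header equals $\ell(u)$, the packet is accepted. Otherwise let $P$ be the piece named in the header $\ell(w)$. If $u$ is a non-boundary node of $P$, the answer is in part 3. If not, a shortest path from $u$ to $w$ contains a boundary node of $P$ and stays in $P$ after the last such node. Therefore
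\[
d(u,w)=\min_{x}\bigl(d(u,x)+d_{P}(x,w)\bigr),
\]
where $x$ ranges over the boundary nodes of $P$ with finite $d_{P}(x,w)$. These nodes lie in one component of $P$, so their distances from $u$ differ by less than $K/2$. The stored residues determine these differences, and the decoder can find a minimising $x$. If $x\ne u$, it returns the port towards $x$. If $x=u$, it returns $\offset(u,\hat P)$ plus the rank stored in $\ell(w)$. In both cases this is a port towards $w$, which proves Theorem~\ref{th:sublinear}.

\subsection{Additive stretch}

Gavoille and Sommer~\cite{GS11} obtained the following bound, up to polylogarithmic factors, at $\beta\approx n^{1/3}$. We include a short proof for the whole range, to show that the dependence on $\beta$ in Theorem~\ref{th:main} is correct.

\begin{theorem}
\label{th:additive}
For $1\le\beta\le n^{1/3}$, unweighted planar graphs on $n$ nodes have a routing scheme with additive stretch $\beta$, labels of length $\Oh(\log n)$, headers of length $\Oh(\log^{2}n)$, and tables of $\Oh((n/\beta^{2})\log^{2}n)$ bits.
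\end{theorem}

We use two known schemes for trees~\cite{FG01,TZ01}. In both, the next port is computed from the tree labels of the current node and the destination. These labels have $\Oh(\log n)$ bits if the scheme may number the edges to the children, and $\Oh(\log^{2}n)$ bits for arbitrary given ports from $\{1,\ldots,n\}$. For $\beta<14$ the trivial tables suffice, so let $\rho=\lfloor\beta/14\rfloor\ge1$.

\paragraph{Clusters.}
Choose a maximal set of \emph{centres} at pairwise distances greater than $2\rho$. A breadth-first search from all centres at once partitions the nodes into \emph{clusters}. Each cluster is spanned by a tree of depth at most $2\rho$ and contains all nodes within distance $\rho$ of its centre. We number the ports as the first tree scheme requires for these trees. The label of a node consists of the number of its cluster and its label in the tree of that cluster.

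If there is only one cluster, we route in its tree and are done. Otherwise, every cluster contains a path with $\rho$ edges starting at its centre, which we call its \emph{shelf}. In particular, the number $N$ of clusters is at most $n/\rho$.

\paragraph{Trees between clusters.}
Contract the clusters to obtain a planar graph on $N$ nodes. Remove a separator of size $\Oh(\sqrt N)$ that leaves components of size at most $2N/3$~\cite{LT79}, and recurse on the components. Call the graphs on which we recurse, including the initial one, \emph{regions}. For a cluster $X$ in the separator of a region, let $T_{X}$ be a breadth-first search tree from the centre of $X$ in the subgraph induced by the clusters of that region. The sizes of nested regions decrease geometrically, so every node belongs to $\Oh(\sqrt N)$ such trees. It stores its label in each of them, using the second tree scheme.

Consider a shortest path between two centres $c$ and $c'$, and the last region that contains all of it. The path meets a cluster $X$ from the separator of this region, so $d_{T_{X}}(c,c')\le d(c,c')+4\rho$. The \emph{directory} of $c$ lists, for every other centre $c'$, such a cluster $X$ and the label of $c'$ in $T_{X}$. We spread its entries evenly over the shelf of $c$. Every node also stores its own label and its ports to its parent in the cluster tree and along the shelf. A table thus has $\Oh((N/\rho+\sqrt N)\log^{2}n)$ bits. This is $\Oh((n/\beta^{2})\log^{2}n)$, because $\sqrt{n/\beta}\le n/\beta^{2}$ for $\beta\le n^{1/3}$.

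\paragraph{Decoder.}
Let $c$ and $c'$ be the centres of the clusters of $u$ and $w$. The packet first climbs to $c$. If $c\ne c'$, it walks along the shelf, copies the entry for $c'$ into its header, returns to $c$, and follows $T_{X}$ to $c'$. Finally it descends to $w$. Since $d(c,c')\le d(u,w)+4\rho$, the route has length at most
\[
2\rho+2\rho+\bigl(d(u,w)+8\rho\bigr)+2\rho\le d(u,w)+\beta.
\]
This proves Theorem~\ref{th:additive}.

\section{Simple extensions}
\label{sec:extensions}

\paragraph{Bounded treewidth.}
In trees, logarithmic labels allow polylogarithmic tables. This breaks down well before we reach all planar graphs.

\begin{corollary}
For all constants $c,\varepsilon>0$ there is a constant $k$ such that shortest-path routing with labels of length $c\log n$ needs tables of average size $\Omega(n^{1-\varepsilon})$ in unweighted planar graphs of treewidth at most $k$ and maximum degree at most 4.
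\end{corollary}

\begin{proof}
Let $a\ge2$ be a power of two with $4c/a<\varepsilon$, and let $k=8a+1$. Apply Proposition~\ref{prop:general} with $\beta=0$, $L=\lceil c\log n\rceil$, and $R=2^{\lceil2(L+1)/a\rceil}$. Then $R^{2}=\Oh(n^{4c/a})$, so $S+1=\Omega(n^{1-4c/a}/\log n)$.
\end{proof}

\paragraph{Minor-closed classes.}
With polylogarithmic labels, there is no intermediate case among minor-closed classes.

\begin{corollary}
Let $\mathcal{G}$ be a minor-closed class. If $\mathcal{G}$ excludes some planar graph, it has a shortest-path routing scheme with labels and tables of $\Oh(\log^{2}n)$ bits. Otherwise, every such scheme with polylogarithmic labels needs tables of average size $\tilde\Omega(n)$.
\end{corollary}

\begin{proof}
The second case is Theorem~\ref{th:main}. In the first case $\mathcal{G}$ has bounded treewidth~\cite{RS86}, and we use the standard separator labels (compare~\cite{GPPR}). Decompose the graph recursively with balanced separators of constant size. A node $v$ lists the $\Oh(\log n)$ separator nodes $x$ of the components that contain it. With each $x$ it stores $d(v,x)$, a port at $v$ towards $x$, and a port at $x$ towards $v$. This list is both its label and its table.

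A shortest path from $u$ to $w$ meets the separator of the last component that contains the whole path. Hence a common entry $x$ that minimises $d(u,x)+d(x,w)$ lies on a shortest path. The required port is in the list of $u$ if $x\ne u$, and in the list of $w$ otherwise.
\end{proof}

\paragraph{Interval routing.}
An interval routing scheme arranges the nodes in a cyclic order. At every node, it describes the set of destinations routed through each edge as a union of intervals of this order~\cite{Gav00}.

\begin{corollary}
There are unweighted planar graphs on $n$ nodes with maximum degree at most 4 in which every shortest-path interval routing scheme uses $\Omega(n/\log^{3}n)$ intervals on some edge.
\end{corollary}

\begin{proof}
By the Gilbert--Varshamov bound, for some power of two $a=\Theta(\log n)$ there are $n$ binary vectors of length $a$ at pairwise Hamming distance at least $a/4$. Take $R=2$ and $\beta=0$, so that $b=\Omega(n/\log^{3}n)$ in~\eqref{eq:choice}. Use $b$ of these vectors as the columns of $M$, and consider $G^{*}(M)$.

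In any cyclic order of the targets, the columns of two consecutive targets differ in at least $a/4$ rows. Thus some row $i$ changes its value at least $b/4$ times around the cycle. By~\eqref{eq:decision}, the node $u_{2}$ on a bridge of row $i$ must route to $t_{p}$ through one of its edges if $M_{i,p}=0$, and through the other if $M_{i,p}=1$. Each of these edges needs at least $b/8$ intervals.
\end{proof}

\section{Conclusions}

With logarithmic labels, shortest-path routing in unweighted planar graphs takes $n/\log^{\Theta(1)}n$ bits per node. With additive stretch $1\le\beta\le n^{1/3}$ it takes $\tilde\Theta(n/\beta^{2})$ bits. Several finer questions remain. For shortest paths, the exponent of the logarithm lies between $1-o(1)$ and $3$. We have not shown that the factor $L^{2}$ in Theorem~\ref{th:main} is the right one for long labels, nor that $\tilde\Oh(n/\beta^{2})$ bits suffice for $n^{1/3}<\beta\le\sqrt n$. Finally, our hard graphs have long faces, and filling these without creating shortcuts would destroy the bound on their size. It would be interesting to know whether unweighted triangulations admit tables of $n^{1-\varepsilon}$ bits.

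\end{document}
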